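\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cons}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{nt}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\tG}{\widetilde G}
\newcommand{\id}{{\rm id}}
\newcommand{\gv}{{\rm gv}}
\newcommand{\Sd}{\mathop{\rm Sd}}
\newcommand{\supp}{\mathop{\rm supp}}
\newcommand{\Vect}{{\rm Vect}}

\begin{document}

\title{Continuous cohomology of the group of real-analytic diffeomorphisms of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Euler class and the Godbillon--Vey class are two classes of degree two on the group of orientation-preserving diffeomorphisms of the circle. We prove that they generate the continuous real cohomology of the subgroup of real-analytic diffeomorphisms, and that the only relation is the vanishing of their product. This answers a question from the list of A.~Navas. We prove the same for cohomology with arbitrary Borel cochains. As a consequence, no power of the Euler class of the real-analytic group has a Borel primitive. The proof uses random infinite compositions of analytic diffeomorphisms as a substitute for Haar measure.
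\end{abstract}

\section{Introduction}

We determine all real characteristic classes of flat real-analytic circle bundles that are given by continuous or by Borel cocycles.

\subsection{Euler cocycle and Bott--Thurston cocycle}

Let $S^1=\R/\Z$. Let $\tG$ be the group of real-analytic diffeomorphisms $f$ of $\R$ such that $f(x+1)=f(x)+1$, with the product $fg=f\circ g$. Its quotient by the integer translations is
$$
G={\rm Diff}^{\omega}_+(S^1).
$$
We give both groups their usual Lie group topology, see Section~\ref{s-top}.

A {\em $k$-cochain} on $G$ is a function $c:G^{k+1}\to\R$ which is {\em invariant}, that is, $c(f_0g,\ldots,f_kg)=c(f_0,\ldots,f_k)$. The differential and the product are
\begin{gather*}
\delta c\,(f_0,\ldots,f_{k+1})=\sum_i(-1)^i c(f_0,\ldots,\widehat{f_i},\ldots,f_{k+1}),\\
(c\cup c')(f_0,\ldots,f_{k+l})=c(f_0,\ldots,f_k)\,c'(f_k,\ldots,f_{k+l}).
\end{gather*}
Continuous cochains give the continuous cohomology $H^*_c(G)$. Borel cochains, with no boundedness condition, give the measurable cohomology $H^*_m(G)$ in the sense of C.~C.~Moore (see~\cite{AM}).

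For $f_0,f_1,f_2\in\tG$ we put
\begin{equation}\label{EB}
\begin{split}
E(f_0,f_1,f_2)&=\int_{S^1}(f_1-f_0)\,d(f_2-f_0),\\
B(f_0,f_1,f_2)&=\int_{S^1}\log\frac{f_1'}{f_0'}\;d\log\frac{f_2'}{f_0'}.
\end{split}
\end{equation}
These are continuous alternating cocycles. They do not change when a constant is added to one of the arguments, so they descend to $G$.

The cocycle $B$ is the Bott--Thurston cocycle~\cite{Bo}, and its class is the Godbillon--Vey class $\gv$. On $\tG$ we have $E=-\delta m$, where $m(f_0,f_1)=\int_{S^1}(f_1-f_0)\,df_0$, and $m(f_0,f_1+1)=m(f_0,f_1)+1$. Thus the class $e$ of $E$ is, up to the choice of sign, the real Euler class of the extension $\Z\to\tG\to G$.

\subsection{Smooth case and real-analytic case}

For the group of $C^\infty$ diffeomorphisms of the circle, A.~Haefliger~\cite[p.~44]{Ha} obtained the algebra $\R[e,\gv]/(e\cdot\gv)$ from an isomorphism of van Est type and the calculation of I.~M.~Gelfand and D.~B.~Fuks~\cite{GF}. Recently S.~Nariman~\cite{N2} described the continuous cohomology of the group of $C^\infty$ diffeomorphisms of any closed manifold. The van Est theorem of~\cite{N2} assumes that the group is modelled on a Fr\'echet space, and this excludes $G$.

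A.~Navas asks in~\cite[\S~11]{Nav} whether $H^*_c(G)$ is generated by the Euler class and the Godbillon--Vey class. Density of $G$ in the smooth group does not decide this. A continuous cochain on $G$ may use the analytic continuation of its arguments, and then it need not extend to smooth diffeomorphisms. So there could be new classes, and there could be new relations.

A new relation has in fact been proposed for the discrete group. S.~Morita~\cite{Mo} proved that all powers of the rational Euler class are non-zero for flat smooth circle bundles. A ``lost theorem'' of W.~Thurston, reported by \'E.~Ghys, asserts that $e^3=0$ rationally for flat real-analytic circle bundles. See~\cite{N1}, where the powers are shown to be non-zero with integer coefficients, and~\cite{KMM}.

\subsection{Main theorem}

\begin{Th}\label{main}
The cocycles~\eqref{EB} define isomorphisms of graded algebras
$$
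\R[e,\gv]/(e\cdot\gv)\;\xrightarrow{\ \sim\ }\;H^*_c(G)\;\xrightarrow{\ \sim\ }\;H^*_m(G).
$$
\end{Th}

Thus the answer to the question of Navas is positive. The odd cohomology vanishes, and $e^j,\gv^j$ is a basis in degree $2j>0$. We note two immediate consequences.

\begin{cons}\label{cor}
\begin{enumerate}
\item For no $j\ge1$ is $E^j$ the coboundary of a Borel cochain on $G$.
\item A central extension of $G$ by $\R$ given by a Borel cocycle is given, after a Borel change of section, by $xE+yB$ for unique $x,y\in\R$.
\end{enumerate}
\end{cons}

\begin{nt}
We do not decide Thurston's assertion, which allows arbitrary cochains. Corollary~\ref{cor} shows that, if it is true, then no primitive of $E^3$ is Borel.
\end{nt}

For a finite-dimensional Lie group one makes a cochain smooth by convolution~\cite{HM}, and then differentiates it~\cite{vE}. The group $G$ has no Haar measure. E.~T.~Shavgulidze constructed measures on groups of diffeomorphisms of finite smoothness which are quasi-invariant under smoother diffeomorphisms, see~\cite{Sh}. Our cochains, however, can be integrated only against a measure carried by $G$ itself.

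For each complex neighbourhood of the circle we construct a compactly supported measure on $G$ that smooths in the directions of all vector fields bounded and holomorphic in this neighbourhood. It is the law of a random infinite composition. A right translation acts on the random parameters by a triangular shift, as in Girsanov's theorem~\cite{Gi}. Since the measure depends on the neighbourhood, we work over one compact subset of $G$ at a time and pass to the limit at the end. The Lie algebra cohomology that appears was calculated by N.~Kawazumi~\cite{Ka}.

\subsection{Organization of the paper}

Section~\ref{s-group} contains the facts on the topology of $G$ that we need and introduces cochains over compact subsets. In Section~\ref{s-meas} we construct the smoothing measures. In Section~\ref{s-borel} we use them to replace Borel cochains by bounded ones. In Section~\ref{s-lie} we compare bounded cochains with Lie algebra cochains. Theorem~\ref{main} is proved in Section~\ref{s-proof}. Appendix~A recalls a standard homotopy for smooth cochains on a convex set.

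\section{The group and its cochains}\label{s-group}

\subsection{Topology}\label{s-top}

For $a>0$ let $\Sigma_a=\{z\in\C:|{\rm Im}\,z|<a\}$. Let $V_a$ be the Banach space of bounded $1$-periodic holomorphic functions on $\Sigma_a$ that are real on $\R$, with the supremum norm $\|\cdot\|_a$. The space $\g$ of real-analytic functions on $S^1$ is the inductive limit of the $V_a$ as $a\to0$, and the transition maps are compact.

The group $\tG=\{\id+u:u\in\g,\ 1+u'>0\}$ has the topology of an open subset of $\g$. With it, $\tG$ and $G$ are topological groups, see~\cite[\S~43]{KM} and~\cite{DS}. Note that $\tG$ is convex and that right multiplications are affine maps.

We use two standard properties of countable inductive limits with compact transition maps. Every compact subset of $\g$ is a compact subset of some $V_a$. A function on $\g^k$, or on an open subset of it, is continuous if it is continuous on every compact subset. It follows that $G$ has a cofinal sequence of compact subsets, and that these are metrizable. A function on $G^k$ is continuous, or Borel, if and only if it is so on every compact subset.

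We also need the following observation. Let $L\subset\tG$ be compact, and let $a>0$. There are $a_1\in(0,a)$ and $\kappa>0$ such that every $f\in L$ is holomorphic on a neighbourhood of the closure of $\Sigma_{a_1}$, with ${\rm Re}\,f'\ge\kappa$ on $\Sigma_{a_1}$. Hence $f$ is injective there, and for all sufficiently small $r$
\begin{equation}\label{inv}
f^{-1}\ \mbox{extends to a holomorphic map}\ \Sigma_r\to\Sigma_{a_1}\subset\Sigma_a\ \mbox{for every}\ f\in L.
\end{equation}

\subsection{Cochains over a compact subset}

The letters $K,K',K''$ will denote compact subsets of $G$ that contain $\id$ and are stable under inversion.

\begin{defin}
A tuple $(f_0,\ldots,f_k)$ is {\em $K$-small} if $f_if_j^{-1}\in K$ for all $i,j$. We denote by
$$
C^*_c(K)\subset C^*_b(K)\subset C^*_m(K)
$$
the complexes of continuous, bounded Borel, and Borel invariant functions on $K$-small tuples. We denote their cohomology by $H^*_c(K)$, $H^*_b(K)$ and $H^*_m(K)$.
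\end{defin}

An invariant function is determined by its values on the tuples with $f_0=\id$, and the $K$-small tuples of this kind form a compact metrizable space. Therefore the restriction maps for $K\subset K'$ are surjective, by Tietze's theorem or by extension by zero. The complexes of continuous and of Borel cochains on $G$ are the inverse limits of the $C^*_c(K)$ and of the $C^*_m(K)$.

\section{Smoothing measures}\label{s-meas}

This section is devoted to the following statement.

\begin{Th}\label{smooth}
Let $0<w\le1/2$. There are $\eta>0$ and a compactly supported Borel probability measure $\mu$ on $G$, invariant under right multiplication by rotations, with the following property. For every Borel function $F:G^{k+1}\to[-1,1]$ the function
$$
(v_0,\ldots,v_k)\longmapsto\int F\bigl(h_0\circ(\id+v_0),\ldots,h_k\circ(\id+v_k)\bigr)\,d\mu(h_0)\cdots d\mu(h_k)
$$
is of class $C^\infty$ on $\{v\in V_w:\|v\|_w<\eta\}^{k+1}$. Its derivative of each order is bounded there by a constant that does not depend on $F$.
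\end{Th}

\subsection{Infinite compositions}

For $m\ge1$ we put
$$
d_m=2^{-m-3}w\le 1/32,\qquad w_1=w,\qquad w_{m+1}=w_m-4d_m.
$$
Then $w_m>w/2$ for all $m$.

Let $\chi_j(x)=\cos2\pi jx$ for $j\ge0$, and $\chi_j(x)=\sin2\pi jx$ for $j<0$. We have $\|\chi_j\|_a\le e^{2\pi a|j|}$. The coefficient of $\chi_j$ in a function $v\in V_a\otimes\C$ has absolute value at most $2\|v\|_ae^{-2\pi a|j|}$. Also,
\begin{equation}\label{geom}
\sum_{j\in\Z}e^{-2\pi d_m|j|}\le1+\frac1{\pi d_m}\le\frac1{d_m}.
\end{equation}

Let $J=\{(m,j):m\ge1,\ j\in\Z\}$, and call $m$ the {\em level} of the index $(m,j)$. Let $\Omega=[-2,2]^J$ with the product topology. For $t\in\Omega$ we define
$$
\lambda_{m,j}=d_m^3e^{-2\pi(w_m-d_m)|j|},\qquad u_m=\sum_jt_{m,j}\lambda_{m,j}\chi_j,\qquad h_m=\id+u_m.
$$
By~\eqref{geom} and Cauchy's inequality,
\begin{equation}\label{um}
\|u_m\|_{w_m-2d_m}\le2d_m^2,\qquad\|u_m'\|_{w_m-3d_m}\le2d_m.
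\end{equation}
Since $\sum2d_m^2<w/4$, the limit
$$
\Phi(t)=\lim_{m\to\infty}h_m\circ\cdots\circ h_1
$$
exists uniformly on $\Omega\times\Sigma_{w/4}$. On $\R$ its derivative is at least $\prod(1-2d_m)>0$. So $\Phi$ is a continuous map $\Omega\to\tG$.

\begin{prop}\label{shift}
There are numbers $\theta_i\in(0,1]$, $i\in J$, with $\sum_i\theta_i<\infty$, and continuous functions $\tau_i(t,v)$ of $t\in\Omega$ and $v\in V_w\otimes\C$, $\|v\|_w<d_1^3/2$, with the following properties.
\begin{enumerate}
\item The function $\tau_i$ is holomorphic in $v$, is real for real $v$, and satisfies $|\tau_i|\le\theta_i$.
\item The function $\tau_i$ depends only on $v$ and on the coordinates of $t$ whose level is less than the level of $i$.
\item If $v$ is real and $s=t-\tau(t,v)$ lies in $\Omega$, then $\Phi(s)\circ(\id+v)=\Phi(t)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $z\in\Sigma_{w_{m+1}}$ the map $\zeta\mapsto z-u_m(\zeta)$ is a contraction of the disc $|\zeta-z|\le d_m/2$, by~\eqref{um}. Therefore $h_m^{-1}$ extends to a holomorphic map $\Sigma_{w_{m+1}}\to\Sigma_{w_m-7d_m/2}$. We define
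$$
v_1=v,\qquad p_m=u_m-v_m,\qquad v_{m+1}=\bigl(p_m\circ(\id+v_m)-p_m\bigr)\circ h_m^{-1}.
$$

Suppose that $\|v_m\|_{w_m}\le d_m^3/2$, which is true for $m=1$. Then $\|p_m\|_{w_m-2d_m}\le3d_m^2$, so $|p_m'|\le3d_m$ on $\Sigma_{w_m-3d_m}$. This strip contains both $\zeta=h_m^{-1}(z)$ and $\zeta+v_m(\zeta)$ for $z\in\Sigma_{w_{m+1}}$. Hence $v_{m+1}$ is well-defined, and
\begin{equation}\label{contr}
\|v_{m+1}\|_{w_{m+1}}\le3d_m\|v_m\|_{w_m}\le d_{m+1}^3/2.
\end{equation}
Thus the induction continues.

We define $\tau_{m,j}$ by the expansion $v_m=\sum_j\tau_{m,j}\lambda_{m,j}\chi_j$. The function $v_m$ is built from $v$ and $u_1,\ldots,u_{m-1}$. Its values depend continuously on $(t,v)$ and holomorphically on $v$. From~\eqref{contr} and $(d_1/d_m)^3=8^{m-1}$ we get
$$
|\tau_{m,j}|\le\theta_{m,j}:=e^{-2\pi d_m|j|}\prod_{l<m}(24\,d_l)\le1.
$$
By~\eqref{geom}, $\sum\theta_{m,j}\le\sum_md_m^{-1}\prod_{l<m}(24\,d_l)$, and this series converges by the ratio test. This proves items 1 and 2.

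The definition of $v_{m+1}$ means that
$$
(h_m-v_m)\circ(\id+v_m)=(\id+v_{m+1})\circ h_m.
$$
Hence, for real $v$, we have on $\R$
$$
(h_m-v_m)\circ\cdots\circ(h_1-v_1)\circ(\id+v)=(\id+v_{m+1})\circ h_m\circ\cdots\circ h_1.
$$
The maps $h_l-v_l$ are the factors of $\Phi(s)$, and $v_{m+1}\to0$. Item 3 follows.
\end{proof}

\subsection{Smoothness of averages}

\begin{proof}[Proof of Theorem~\ref{smooth}]
We put $\eta=d_1^3/4$. We fix a $C^\infty$ probability density $\rho$ on $\R$ supported in $[-1,1]$. Let $s=(s_i)_{i\in J}$ have independent coordinates with density $\rho$. In Steps 1--3 we prove the smoothing property for the law of $\Phi(s)$. We write the argument for $k=0$. For general $k$ one replaces $J$ by $k+1$ copies of $J$ and $v$ by $(v_0,\ldots,v_k)$.

{\em Step 1.} Let $v\in V_w$ and $\|v\|_w<\eta$. By Proposition~\ref{shift}, the equation $t=s+\tau(t,v)$ can be solved level by level, and it has a unique solution $t(s,v)\in\Omega$. We have
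$$
\Phi(s)\circ(\id+v)=\Phi(t(s,v)).
$$
So it is enough to study the expectation $\Psi_\varphi(v)=\mathbb E\,\varphi(t(s,v))$ for Borel functions $\varphi:\Omega\to[-1,1]$.

For a finite subset $J_0\subset J$ we define $t^{J_0}(s,v)$ and $\Psi^{J_0}_\varphi$ in the same way, with $\tau_i$ replaced by $0$ for $i\notin J_0$. Induction on the level shows that $t^{J_0}(s,v)\to t(s,v)$ in $\Omega$ when $J_0$ increases to $J$.

{\em Step 2.} By item 2 of Proposition~\ref{shift} and Fubini's theorem,
\begin{equation}\label{dens}
\Psi_\varphi^{J_0}(v)=\int_\Omega\varphi(t)\prod_{i\in J_0}\rho\bigl(t_i-\tau_i(t,v)\bigr)\,dt_i\prod_{i\notin J_0}\rho(t_i)\,dt_i.
\end{equation}
Fix $r\ge1$. We apply Cauchy's inequalities to $\tau_i$ and use that $\theta_i\le1$. This shows that the derivatives of $\rho(t_i-\tau_i(t,v))$ in $v$ of orders $1,\ldots,r$ have norms at most $M_r\theta_i$, where $M_r$ does not depend on $i$, $t$ or $v$.

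We differentiate~\eqref{dens} $r$ times by the Leibniz rule. The terms correspond to maps $\{1,\ldots,r\}\to J_0$. In a given term we bound $|\varphi|$ by $1$ and each differentiated factor by $M_r\theta_i$, and we keep the other factors. Then we integrate over the $t_i$, $i\in J_0$, in order of decreasing level. A factor that was kept contributes $1$, and a differentiated factor contributes $4M_r\theta_i$.

We group the terms by the partition $\pi$ of $\{1,\ldots,r\}$ into the fibres of the map, and obtain
\begin{equation}\label{bounds}
\bigl\|\partial_v^r\,\Psi_\varphi^{J_0}(v)\bigr\|\le N_r:=\sum_\pi\Bigl(4M_r\sum_{i\in J}\theta_i\Bigr)^{|\pi|}.
\end{equation}
The constant $N_r$ depends neither on $J_0$ nor on $\varphi$.

{\em Step 3.} Consider the smooth functions on the ball $\|v\|_w<\eta$ whose $r$-th derivatives are bounded by $N_r$ for all $r\ge1$. This class is closed under pointwise limits. Indeed, on finite-dimensional affine slices all derivatives converge by the Arzel\`a--Ascoli theorem, and the estimates for Taylor remainders pass to the limit.

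By Step 1 and~\eqref{bounds}, $\Psi_\varphi$ lies in this class when $\varphi$ is continuous. By dominated convergence, the Borel functions $\varphi:\Omega\to[-1,1]$ for which $\Psi_\varphi$ lies in the class are closed under pointwise limits of sequences. So this holds for all Borel functions $\varphi:\Omega\to[-1,1]$.

{\em Step 4.} Let $\mu$ be the law in $G$ of $\Phi(s)\circ R$, where $R$ is an independent uniformly distributed rotation. We have $R\circ(\id+v)=(\id+v\circ R^{-1})\circ R$, and $v\mapsto v\circ R^{-1}$ is a linear isometry of $V_w$. So for each fixed $R$ the bounds of Step 3 hold with the same constants. Integration over $R$ preserves them.
\end{proof}

\section{From Borel cochains to bounded cochains}\label{s-borel}

For locally compact groups, T.~Austin and C.~C.~Moore~\cite{AM} regularize measurable cocycles by using the fact that a measurable function is bounded outside a set of small Haar measure. Here we follow the same principle, with the measures of Theorem~\ref{smooth}.

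\subsection{Overlap of translated measures}

\begin{prop}\label{overlap}
Let $Y\subset G$ be compact, and let $N\ge1$. There are compactly supported probability measures $\mu,\nu$ on $G$ and $\kappa>0$ such that for every $y\in Y$ and every Borel set $Z\subset G$
$$
\nu\{h:hy\in Z\}<\kappa\quad\Longrightarrow\quad\mu(Z)<1/N.
$$
\end{prop}

\begin{proof}
Choose $w\le1/2$ such that $Y^{-1}Y$ is the image of a compact subset of $\id+V_w$, and take $\mu$ from Theorem~\ref{smooth}. The bound for the first derivative gives $\eta'>0$ such that, for all $Z$,
$$
\bigl|\mu\{h:h\circ(\id+v)\in Z\}-\mu(Z)\bigr|<\frac1{2N}\qquad\mbox{if}\quad\|v\|_w<\eta'.
$$
By compactness there are $y_1,\ldots,y_l\in Y$ such that for every $y\in Y$ one of the elements $y_i^{-1}y$ has the form $\id+v$ with $\|v\|_w<\eta'$. Let $\nu$ be the average of the images of $\mu$ under the maps $h\mapsto hy_i^{-1}$. Then
$$
\nu\{h:hy\in Z\}\ge\frac1l\Bigl(\mu(Z)-\frac1{2N}\Bigr),
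$$
and we can take $\kappa=1/(2Nl)$.
\end{proof}

\subsection{Barycentric subdivision}

\begin{prop}\label{bounded}
For every $K$ and $k\ge1$ there is $K'\supset K$ with the following property. If $c\in C^k_m(K')$ and $\delta c$ is bounded, then the restriction of $c$ to $K$ belongs to $C^k_b(K)+\delta C_m^{k-1}(K)$.
\end{prop}

\begin{proof}
Put $Y_0=\{\id\}$. For $j=1,\ldots,k$ we apply Proposition~\ref{overlap} with $Y=Y_{j-1}K$ and $N=(j+1)!$. This gives $\mu_j,\nu_j,\kappa_j$, and we put $Y_j=\supp\mu_j$. Let $W=\bigcup_jY_jK$ and $K'=WW^{-1}$. We extend $c$ by zero to all tuples.

{\em Step 1.} Let $R>0$. We call a tuple $(z_0,\ldots,z_k)$ {\em good} if $|c(z_0,\ldots,z_k)|\le R$. By descending induction on $j$, we call $(z_0,\ldots,z_{j-1})$ good if
$$
\nu_j\{h:(z_0,\ldots,z_{j-1},hz_{j-1})\ \mbox{is not good}\}<\kappa_j.
$$
The sets of good tuples are Borel and invariant, and they increase with $R$. By descending induction and countable additivity, each tuple is good for all large $R$. We fix $R$ such that $(\id)$ is good. Then every tuple of length one is good.

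{\em Step 2.} For $K$-small tuples $\sigma=(f_0,\ldots,f_j)$ with $j\le k$ we construct a point $\beta(\sigma)\in Y_jf_0$. It will be Borel in $\sigma$, will satisfy $\beta(\sigma g)=\beta(\sigma)g$, and will have the following property: for every complete flag of faces $\sigma_0\subset\cdots\subset\sigma_j=\sigma$, the tuple $(\beta(\sigma_0),\ldots,\beta(\sigma_j))$ is good.

We put $\beta(f_0)=f_0$. Now let $j\ge1$ and $f_0=\id$. By induction, each of the $(j+1)!$ flags gives a good tuple $(\beta(\sigma_0),\ldots,\beta(\sigma_{j-1}))$ whose last entry lies in $Y_{j-1}K$. Let $Z$ be the set of those $z$ that do not extend it to a good tuple. By Proposition~\ref{overlap}, $\mu_j(Z)<1/(j+1)!$. Hence the set of $z\in Y_j$ that are suitable for all flags has positive $\mu_j$-measure.

A Borel subset of a product of standard Borel spaces, all of whose sections have positive measure for a fixed probability measure, contains the graph of a Borel map~\cite[Cor.~18.7]{Ke}. This gives $\beta(\sigma)$ when $f_0=\id$, and we extend $\beta$ by equivariance.

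{\em Step 3.} We work with integral linear combinations of tuples, with the usual boundary $\partial$. In degree zero we put $\Sd=\id$ and $\Theta=0$. For a $K$-small tuple $\sigma=(f_0,\ldots,f_j)$ with $1\le j\le k$ we put
$$
\Sd\sigma=(-1)^j\bigl(\Sd\partial\sigma,\ \beta(\sigma)\bigr),\qquad\Theta\sigma=\bigl(f_0,\ \sigma-\Sd\sigma-\Theta\partial\sigma\bigr),
$$
where the brackets mean that a last, respectively a first, entry is adjoined. As for the usual barycentric subdivision, $\Sd$ commutes with $\partial$, and $\sigma-\Sd\sigma=\partial\Theta\sigma+\Theta\partial\sigma$.

Every entry of a tuple occurring here is the value of $\beta$ on a face of $\sigma$, so it lies in $Wf_0$. Thus all these tuples are $K'$-small. For $j=k$ we obtain
$$
c=c\circ\Sd+\,(\delta c)\circ\Theta+\delta(c\circ\Theta)
$$
on $K$-small tuples. The first term is bounded by $(k+1)!\,R$, by Step 2. The second term is bounded because $\delta c$ is bounded and the number of tuples in $\Theta\sigma$ is bounded in terms of $k$.
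\end{proof}

\section{Passage to Lie algebras}\label{s-lie}

\subsection{Vector fields on an annulus}

For $r>0$ let $\g_r$ be the space of all $1$-periodic holomorphic functions on $\Sigma_r$ that are real on $\R$, with the topology of locally uniform convergence and the bracket $[u,v]=uv'-u'v$. Then $\g_r\otimes\C$ is the Lie algebra of holomorphic vector fields on the annulus $\Sigma_r/\Z$. The constant function $1$ generates the rotations, and we denote by $\iota$ the contraction with it.

Let $A^*(\g_r)$ be the complex of continuous Chevalley--Eilenberg cochains $\alpha$ such that $\iota\alpha=\iota\,d\alpha=0$. These cochains are invariant under rotations. We define $A^*(\Vect)$ in the same way for the Lie algebra $\Vect$ of $C^\infty$ vector fields on $S^1$. Both complexes contain the $2$-cocycles
$$
\varepsilon(u,v)=2\int_{S^1}u\,dv,\qquad\gamma(u,v)=2\int_{S^1}u'\,dv'.
$$

We use three known results on continuous Lie algebra cohomology with trivial coefficients.
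\begin{enumerate}
\item (Gelfand--Fuks~\cite{GF}, see~\cite[\S~2.4]{Fu}.) The algebra $H^*(\Vect)$ is the free graded commutative algebra on the classes of $\gamma$ and of the $3$-cocycle $\vartheta$ given by the Wronskian at the point $0$.
\item (See~\cite[p.~44]{Ha} and~\cite{Mo}.) The cohomology of $A^*(\Vect)$ is $\R[\varepsilon,\gamma]/(\varepsilon\gamma)$.
\item (Kawazumi~\cite{Ka}, see also~\cite[\S~3]{Wa}, and~\cite{HK} for the algebraic version.) For an annulus $X$, the cohomology algebra of the Lie algebra of holomorphic vector fields on $X$ is $H^*({\rm Map}(X,S^3),\C)$. This is the free graded commutative algebra on one generator of degree $2$ and one of degree $3$.
\end{enumerate}

\begin{prop}\label{lie}
For every $r>0$ the cohomology of $A^*(\g_r)$ is $\R[\varepsilon,\gamma]/(\varepsilon\gamma)$.
\end{prop}

\begin{proof}
The value $\gamma(e^{2\pi inx},e^{-2\pi inx})$ is a non-zero constant times $n^3$, while for a coboundary this value is linear in $n$. The cocycle $\vartheta$ is a non-zero top form on the subalgebra $\mathfrak{sl}_2(\R)$ spanned by $1,\cos2\pi x,\sin2\pi x$. So both classes are non-zero on $\g_r$. By results 1 and 3, the restriction $H^*(\Vect)\to H^*(\g_r)$ is an isomorphism.

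For either Lie algebra, let $C^*_{\rm rot}$ be the complex of continuous cochains invariant under rotations. By averaging and Cartan's formula it computes the whole continuous cohomology. The sequence
$$
0\longrightarrow A^*\longrightarrow C^*_{\rm rot}\stackrel{\iota}{\longrightarrow}A^{*-1}\longrightarrow0
$$
is exact, since the wedge product with $u\mapsto\int_{S^1}u\,dx$ is a right inverse of $\iota$. The five lemma and induction on the degree now show that $A^*(\Vect)\to A^*(\g_r)$ is a quasi-isomorphism. It remains to apply result 2.
\end{proof}

\subsection{Differentiation and integration}\label{s-DI}

We fix $K$ and make the following choices, in this order.
\begin{itemize}
\item Let $\widetilde K$ be the set of lifts $f\in\tG$ of elements of $K$ with $f(0)\in[0,1]$. It is compact in some $\id+V_{a_0}$. Its closed convex hull $L$ is compact and lies in $\tG$.
\item By~\eqref{inv}, we choose $a<a_0$ such that $f^{-1}$ maps $\Sigma_{2a}$ into $\Sigma_{a_0}$ for every $f\in L$.
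\item Let $U$ be a bounded convex open neighbourhood of $L$ in $\id+V_a$, so small that the derivatives of its elements have a common positive lower bound on $\R$. Its closure $\overline U$ in $\tG$ is compact.
\end{itemize}

\begin{defin}
Let $C^k_\infty(U)$ be the space of functions on the set of tuples
$$
(f_0g+x_0,\ldots,f_kg+x_k),\qquad f_i\in U,\quad g\in\tG,\quad x_i\in\R,
$$
whose value does not depend on $g$ and on the $x_i$, and is a $C^\infty$ function of $(f_0,\ldots,f_k)\in U^{k+1}$.
\end{defin}

These spaces form a complex, which contains all products of $E$ and $B$. There is a restriction map $C^*_\infty(U)\to C^*_c(K)$.

For $F\in C^k_\infty(U)$ let $\omega_F$ be the $k$-form on $U$ given by formula~\eqref{omega} in Appendix~A. Invariance of $F$ gives
\begin{equation}\label{invform}
(\omega_F)_f(v_1,\ldots,v_k)=(\omega_F)_{\id}(v_1\circ f^{-1},\ldots,v_k\circ f^{-1})
\end{equation}
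whenever $f\in U$ and all $v_i$ and $v_i\circ f^{-1}$ lie in $V_a$. We denote by $DF$ the restriction of $(\omega_F)_{\id}$ to $\g_{2a}\subset V_a$.

In the other direction we integrate over simplices, as in~\cite{Du}. For a $K$-small tuple we choose lifts $f_0,\ldots,f_k\in\tG$. We put $f_t=f_0+\sum_{i\ge1}t_i(f_i-f_0)$ for $t$ in the standard simplex $\Delta^k$, and $\xi_i(t)=(f_i-f_0)\circ f_t^{-1}$. For $\alpha\in A^k(\g_{2a})$ we define
$$
I\alpha\,(f_0,\ldots,f_k)=\int_{\Delta^k}\alpha\bigl(\xi_1(t),\ldots,\xi_k(t)\bigr)\,dt_1\cdots dt_k.
$$

\begin{prop}\label{DI}
\begin{enumerate}
\item The maps $D:C^*_\infty(U)\to A^*(\g_{2a})$ and $I:A^*(\g_{2a})\to C^*_c(K)$ are well-defined maps of complexes.
\item The composition $ID$ is homotopic to the restriction $C^*_\infty(U)\to C^*_c(K)$.
\item We have $D(E^i\cup B^j)=\varepsilon^i\wedge\gamma^j$.
\end{enumerate}
\end{prop}

\begin{proof}
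1. For $\xi\in\g_{2a}$ the map $f\mapsto\xi\circ f$ is a smooth vector field on a neighbourhood of $\id$ in $U$. These fields have the same brackets as the elements of $\g_{2a}$. By~\eqref{invform}, the values of $\omega_F$ on them are constant. Since $d\omega_F=\omega_{\delta F}$, the formula for the exterior derivative gives $dDF=D\delta F$. Adding constants to the arguments does not change $F$ or $\delta F$, so $\iota DF=\iota\,dDF=0$.

The $\xi_i(t)$ do not change when all $f_i$ are multiplied on the right by the same element. A change of lifts adds constants to them and rotates them simultaneously, which does not affect the value of $\alpha$. So we may assume that $f_0=\id$ and $f_i\in\widetilde K$. Then $f_t\in L$. By the choice of $a$ and the implicit function theorem, $\xi_i(t)$ lies in $\g_{2a}$, is smooth in $t$, and is jointly continuous in $t$ and the tuple. Thus $I\alpha\in C^k_c(K)$.

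Differentiating the equality $\partial f_t/\partial t_j=\xi_j\circ f_t$ gives the Maurer--Cartan equation
$$
\partial\xi_j/\partial t_i-\partial\xi_i/\partial t_j+[\xi_i,\xi_j]=0.
$$
Together with Stokes' theorem it gives $\delta I\alpha=I\,d\alpha$.

2. Let $\sigma:t\mapsto f_t$ be the affine simplex above. By~\eqref{invform}, $IDF(\sigma)=\int_\sigma\omega_F$. We use the homotopy $Q$ of Proposition~\ref{app}. The value $QF(\sigma)$ depends only on the pull-back of $F$ by $\sigma$, so it is invariant and does not depend on the lifts. It is continuous in the vertices $f_i\in\widetilde K$, because $F$ is smooth on $U$.

3. From~\eqref{EB} we have $DE=\varepsilon$ and $DB=\gamma$. Let $F$ be $E$ or $B$, and let $F'\in C^*_\infty(U)$. In the mixed derivative of $F(f_0,f_1,f_2)F'(f_2,\ldots)$ on the diagonal, the term in which the derivative in $f_2$ falls on $F'$ is zero, since $F(f_0,f_1,f_0)=0$. Hence $D(F\cup F')=DF\wedge DF'$.
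\end{proof}

\subsection{Averaging of cochains}\label{s-av}

We continue the choices of Section~\ref{s-DI}. By~\eqref{inv}, there is $w\le1/2$ such that $f^{-1}$ maps $\Sigma_w$ into $\Sigma_a$ for every $f\in\overline U$. Let $\mu$ be the measure of Theorem~\ref{smooth} for this $w$. Let $W$ be the compact subset $(\supp\mu\cup\{\id\})\,\overline U$ of $G$, and put $K'=WW^{-1}$. For $c\in C^k_b(K')$ we define
\begin{align*}
Sc\,(f_0,\ldots,f_k)&=\int c(h_0f_0,\ldots,h_kf_k)\,d\mu(h_0)\cdots d\mu(h_k),\\
Tc\,(f_0,\ldots,f_{k-1})&=\sum_{i=0}^{k-1}(-1)^i\int c(f_0,\ldots,f_i,h_if_i,\ldots,h_{k-1}f_{k-1})\prod_{l=i}^{k-1}d\mu(h_l).
\end{align*}
For $f_i\in U$ all tuples under the integrals are $K'$-small. The usual prism calculation gives
\begin{equation}\label{prism}
\delta S=S\delta,\qquad Sc-c=\delta Tc+T\delta c.
\end{equation}

\begin{prop}\label{av}
\begin{enumerate}
\item The operator $S$ maps $C^*_b(K')$ to $C^*_\infty(U)$.
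\item A cocycle $c\in C^k_b(K')$ is cohomologous to $IDSc$ in $C^*_b(K)$. If $c$ is continuous, then this holds in $C^*_c(K)$.
\item If $p$ is a linear combination of $E^j$ and $B^j$, then $DSp$ is cohomologous to $Dp$ in $A^*(\g_{2a})$.
\end{enumerate}
\end{prop}

\begin{proof}
1. The function $Sc$ is invariant. It does not change when constants are added to the arguments, because $\mu$ is invariant under right multiplication by rotations. For $f\in U$ we have
$$
h\circ(f+v)=h\circ(\id+v\circ f^{-1})\circ f,
$$
and $v\mapsto v\circ f^{-1}$ is a bounded linear map $V_a\to V_w$. We extend $c$ by zero and apply Theorem~\ref{smooth} to a multiple of the function $(h_0,\ldots,h_k)\mapsto c(h_0f_0,\ldots,h_kf_k)$. It shows that $Sc$ is smooth near $(f_0,\ldots,f_k)$.

2. On $K$-small tuples $Tc$ is bounded and Borel, and it is continuous if $c$ is. Now we use~\eqref{prism} and item 2 of Proposition~\ref{DI}.

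3. By~\eqref{EB}, $p$ is a smooth function of its arguments for the $C^2$ topology on the circle. The map $f\mapsto h\circ f$ from $U$ to $C^2$ maps is smooth, and its derivatives are locally bounded uniformly in $h\in\supp\mu$. Hence $Tp$ is smooth on $U^{2j}$. Like $p$, it does not change when constants are added to the arguments. So $Sp-p=\delta Tp$ holds in $C^*_\infty(U)$, and we apply $D$.
\end{proof}

\section{Calculation of the cohomology}\label{s-proof}

\subsection{Cohomology over compact subsets}

Let $P^0$ be the space of constants. For $j\ge1$ let $P^{2j}$ be the span of $E^j$ and $B^j$, and let $P^{2j-1}=0$. By Proposition~\ref{lie} and item 3 of Proposition~\ref{DI}, the map $D$ induces an isomorphism
\begin{equation}\label{P}
P^k\;\xrightarrow{\ \sim\ }\;H^k(A^*(\g_{2a})),
\end{equation}
and $P^{2j}$ has dimension two. Below, $\bullet$ stands for either of the indices $c$ and $m$.

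\begin{prop}\label{pro}
Let $k\ge0$.
\begin{enumerate}
\item For every $K$ there is $K''\supset K$ such that the image of $H^k_\bullet(K'')$ in $H^k_\bullet(K)$ equals the image of $P^k$.
\item The map $P^k\to H^k_\bullet(K)$ is injective for all sufficiently large $K$.
\end{enumerate}
\end{prop}

\begin{proof}
Both statements are clear for $k=0$, so let $k\ge1$.

1. We take $U$, $a$ and $K'$ as in Sections~\ref{s-DI} and~\ref{s-av}. Let $K''$ be the set given by Proposition~\ref{bounded} for $K'$ and $k$. A Borel cocycle over $K''$ becomes cohomologous over $K'$ to a bounded cocycle, and a continuous cocycle is bounded already. So we consider a cocycle $c\in C^k_b(K')$.

By~\eqref{P}, $DSc=Dp+d\alpha$ with $p\in P^k$ and $\alpha\in A^{k-1}(\g_{2a})$. By Propositions~\ref{av} and~\ref{DI}, over $K$ we have
$$
c\ \sim\ IDSc=IDp+\delta I\alpha\ \sim\ p.
$$
All primitives here are Borel, and they are continuous if $c$ is continuous.

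2. It is enough to treat Borel cochains and even $k\ge2$. We make the choices of Sections~\ref{s-DI} and~\ref{s-av} for the compact set $\{\id\}$, and obtain $U$, $a$ and $K'$. Let $K''$ be the set given by Proposition~\ref{bounded} for $K'$ and $k-1$.

Suppose that $p\in P^k$ and $p=\delta b$ with $b\in C^{k-1}_m(K'')$. Since $p$ is bounded over $K''$, Proposition~\ref{bounded} gives $b'\in C^{k-1}_b(K')$ with $p=\delta b'$ over $K'$. Then $DSp=d\,DSb'$. By item 3 of Proposition~\ref{av}, $Dp$ is a coboundary, so $p=0$ by~\eqref{P}. This proves injectivity for every compact set containing $K''$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{main}]
We choose a cofinal sequence $K_1\subset K_2\subset\cdots$ of compact sets. The complexes $C^*_\bullet(K_n)$ form a tower with surjective maps. So we have the Milnor exact sequence (see~\cite[Th.~3.5.8]{We})
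$$
0\longrightarrow{\varprojlim}^1H_\bullet^{k-1}(K_n)\longrightarrow H^k_\bullet(G)\longrightarrow\varprojlim H^k_\bullet(K_n)\longrightarrow0.
$$
By Proposition~\ref{pro}, in every degree the tower of cohomology groups satisfies the Mittag-Leffler condition, and for large $n$ the stable image in $H^k_\bullet(K_n)$ is a copy of $P^k$. Hence the left term vanishes and the right term is $P^k$. Thus $P^k\to H^k_\bullet(G)$ is an isomorphism, both for continuous and for Borel cochains.

It remains to check the relation. By Proposition~\ref{DI}, over every $K_n$ the cocycle $E\cup B$ is cohomologous to $I(\varepsilon\wedge\gamma)$, which is a coboundary by Proposition~\ref{lie}. Since $H^4_\bullet(G)=\varprojlim H^4_\bullet(K_n)$, we obtain $e\cdot\gv=0$.
\end{proof}

\appendix
\section{Smooth cochains on a convex set}

We recall the comparison of smooth Alexander--Spanier cochains with differential forms, in the form used in Section~\ref{s-DI}.

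Let $U$ be a convex open subset of an affine Banach space, or a simplex. For a smooth function $F$ on $U^{k+1}$ we define a $k$-form on $U$ by
\begin{equation}\label{omega}
(\omega_F)_f(v_1,\ldots,v_k)=\sum_{\pi\in S_k}{\rm sgn}(\pi)\,\frac{\partial^k}{\partial s_1\cdots\partial s_k}\Big|_{s=0}F\bigl(f,f+s_1v_{\pi(1)},\ldots,f+s_kv_{\pi(k)}\bigr).
\end{equation}
This construction commutes with affine maps, and $d\omega_F=\omega_{\delta F}$. It is enough to check the last equality in finite dimension and for products $F=\varphi_0\otimes\cdots\otimes\varphi_k$, where $\omega_F=\varphi_0\,d\varphi_1\wedge\cdots\wedge d\varphi_k$. We identify a tuple $\sigma\in U^{k+1}$ with the affine map $\Delta^k\to U$ that has these vertices.

\begin{prop}\label{app}
There are continuous linear functionals $q_k$ on $C^\infty((\Delta^k)^{k+2})$, $k\ge0$, such that the operator $Q$ of degree $-1$ given by $QF(\sigma)=q_{\dim\sigma}(\sigma^*F)$ satisfies
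$$
F(\sigma)-\int_\sigma\omega_F=(\delta QF+Q\delta F)(\sigma).
$$
\end{prop}

\begin{proof}
For fixed $k$, the continuous duals of the spaces $C^\infty((\Delta^k)^{j+1})$, $j\ge0$, form a chain complex with differential $\partial$ dual to $\delta$. It is acyclic in positive degrees: a contraction is given by inserting a fixed vertex as the first argument.

Let $r_k$ be the chain of degree $k$ that sends $F$ to its value on the tuple of vertices minus $\int_{\Delta^k}\omega_F$. Let $\phi_i:\Delta^{k-1}\to\Delta^k$ be the face maps. Then $r_0=0$, and $\partial r_k=\sum_i(-1)^i\phi_{i*}r_{k-1}$ by Stokes' theorem. We put $q_0=0$. By induction, $r_k-\sum_i(-1)^i\phi_{i*}q_{k-1}$ is a cycle, and we choose $q_k$ with this boundary. Evaluation on $\sigma^*F$ gives the required formula.
\end{proof}

\end{document}
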